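\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DQ}{\mathsf{D}_{\mathrm{qc}}}
\newcommand{\DB}{\mathsf{D}^b_{\mathrm{coh}}}
\newcommand{\PERF}{\mathsf{Perf}}
\newcommand{\IP}{\mathsf{IndPerf}}
\newcommand{\RG}{\mathsf{R}\Gamma}
\newcommand{\RHom}{\mathsf{R}\mathrm{Hom}}
\newcommand{\ideal}[1]{\langle #1\rangle_{\otimes}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
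\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\supph}{supph}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\numberwithin{equation}{section}

\title{The Balmer spectrum of a wild stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the thick $\otimes$-ideals of perfect complexes on every quasi-compact and quasi-separated algebraic stack with finite stabilizers. The stack may be wild and its diagonal need not be separated. In the noetherian case we also classify the localizing $\otimes$-ideals of ind-perfect complexes. The resulting decomposition of the Balmer spectrum along residual gerbes extends to noetherian stacks with affine stabilizers that satisfy the Thomason condition. It can fail when the stabilizers are not affine.
\end{abstract}
\maketitle

\section{Introduction}
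Let $X$ be a quasi-compact and quasi-separated algebraic stack, and let $\Sp(X)$ be the Balmer spectrum \cite{Bal05} of its category $\PERF(X)$ of perfect complexes. To know the space $\Sp(X)$ is to know all thick $\otimes$-ideals of $\PERF(X)$. For schemes, Thomason's theorem \cite{Tho97} says that $\Sp(X)=|X|$.

Suppose that the diagonal of $X$ is quasi-finite and separated. Hall \cite[Thm.~1.1]{Hal16} showed that the Thomason subsets of $|X|$ classify those thick $\otimes$-ideals that consist of compact objects of $\DQ(X)$. When $X$ is tame there are no others, and $\Sp(X)=|X|$ \cite[Thm.~1.2]{Hal16}. A wild stack has more. For a finite group scheme $G$ over a field $k$, the space $\Sp(BG)$ is the homogeneous spectrum $\spec^h H^*(G,k)$ \cite{BCR97,FP07}. Lau \cite{Lau23,Lau26} extended this to \emph{well-nigh affine} stacks, which are those admitting a finite locally free covering by an affine scheme.

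Our first result treats all stacks with finite stabilizers, that is, with quasi-finite diagonal. Write $i_x\colon \G_x\to X$ for the residual gerbe at $x\in|X|$ and put
\[
\Pi(X)=\coprod_{x\in|X|}\spec^h H^*(\G_x,\Orb).
\]
This set is functorial in $X$. If $W$ is well-nigh affine, then $\Pi(W)=\spec^h H^*(W,\Orb)$ (Theorem \ref{T:lau}). Declare a subset of $\Pi(X)$ to be open if its preimage in $\spec^hH^*(W,\Orb)$ is open for every morphism $W\to X$ with $W$ well-nigh affine. Since each $\G_x$ is well-nigh affine, the $i_x$ induce a map $\Pi(X)\to\Sp(X)$.

\begin{theorem}[Classification of thick $\otimes$-ideals]\label{T:main}
Let $X$ be a quasi-compact and quasi-separated algebraic stack with finite stabilizers. Then
\[
\Pi(X)\to\Sp(X)
\]
is a homeomorphism. Hence the thick $\otimes$-ideals of $\PERF(X)$ correspond bijectively to the Thomason subsets of $\Pi(X)$.

Moreover, $\spec^hH^*(W,\Orb)\to\Pi(X)$ is a quotient map for every finitely presented Nisnevich covering $W\to X$ with $W$ well-nigh affine.
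\end{theorem}

Such coverings always exist (Theorem \ref{T:pres}). No coarse space, resolution property or noetherian hypothesis is needed. For instance, the theorem applies to:
\begin{itemize}
\item the stacks $\overline{\mathcal{M}}_{g,n}$ over $\Z$;
\item $[Y/G]$ for any action with finite stabilizers, proper or not, of an algebraic group $G$ on a variety $Y$ in any characteristic.
\end{itemize}

The projection $\pi\colon\Pi(X)\to|X|$ has a section $\sigma$, which sends $x$ to the ideal $H^{>0}(\G_x,\Orb)$. This section detects compactness.

\begin{corollary}\label{C:compact}
Let $X$ be as in Theorem \ref{T:main}. The thick $\otimes$-ideals of $\DQ(X)^c$ correspond bijectively to the Thomason subsets of $\Pi(X)$ contained in $\sigma(|X|)$. If the diagonal of $X$ is separated, these are exactly the images of the Thomason subsets of $|X|$.
\end{corollary}

The second sentence recovers Hall's classification. It is false for non-separated diagonals (Example \ref{E:nonsep}). We can also pass to the ind-completion $\IP(X)$ of $\PERF(X)$, which equals $\DQ(X)$ when $X$ is a scheme.

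\begin{theorem}[Classification of localizing $\otimes$-ideals]\label{T:loc}
Let $X$ be a noetherian algebraic stack with finite stabilizers. Then the localizing $\otimes$-ideals of $\IP(X)$ correspond bijectively to the subsets of $\Pi(X)$.
\end{theorem}

For affine schemes this is due to Neeman \cite{Nee92}. For $BG$ over a field it is the theorem of \cite{BIK11,BIKP18}, on which our proof depends. For $BG$ over a noetherian ring it was proved in \cite{BBIKP}; see also \cite{Gom25}.

Finally, we allow stabilizers of positive dimension. A noetherian stack $X$ satisfies the \emph{Thomason condition} if $\DQ(X)$ is compactly generated and every closed subset of $|X|$ is the cohomological support of a perfect complex. Under this condition, Hall and Rydh \cite[Thms.~B \& C]{HR17b} classified the thick $\otimes$-ideals of $\DQ(X)^c$, and deduced that $\Sp(X)=|X|$ if $\Orb_X$ is compact. The next result does not require $\Orb_X$ to be compact.

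\begin{theorem}\label{T:affine}
Let $X$ be a noetherian algebraic stack with affine stabilizers that satisfies the Thomason condition. Then there is a continuous map $\Sp(X)\to|X|$ whose fibre over each $x$ is identified by $i_x$ with the space $\Sp(\G_x)$. In particular, the map
\begin{equation}\label{eq:fibres}
\coprod_{x\in|X|}\Sp(\G_x)\to\Sp(X)
\end{equation}
is bijective.
\end{theorem}

One might hope that \eqref{eq:fibres} is bijective for every noetherian stack. This is false: Appendix \ref{A:elliptic} gives a stack of finite type over $\mathbb{C}$ that satisfies the Thomason condition and for which \eqref{eq:fibres} is not injective. We do not decide whether the Thomason condition can be dropped from Theorem \ref{T:affine}. Unlike Theorem \ref{T:main}, that theorem also leaves undetermined the specializations between different fibres.

The proof of Theorem \ref{T:main} uses Nisnevich d\'evissage, as in \cite{Hal16}, with Lau's theorem as the local input. The main difficulty is to construct perfect complexes with prescribed support. Thomason's extension theorem \cite{TT90} concerns compact objects, so it cannot be applied to arbitrary perfect complexes on a wild stack. We single out a class of complexes that do extend and that is large enough to realize every support. For Theorem \ref{T:affine} we instead obtain non-compact complexes as exterior powers of compact ones.

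\subsection*{Assumptions and conventions}
All algebraic stacks are quasi-compact and quasi-separated. Residual gerbes then exist and each $i_x$ is a quasi-affine monomorphism \cite[Thm.~B.2]{Ryd11}. We regard $\DQ(X)$ and $\PERF(X)$ as stable $\infty$-categories, and all functors are derived. We use repeatedly that $\RG(X,-)$ commutes with filtered colimits of uniformly bounded below complexes.

We write $\thick(S)$ and $\ideal{S}$ for the thick subcategory and the thick $\otimes$-ideal generated by $S$. A perfect complex $P$ has a cohomological support $\supph(P)\subseteq|X|$ and a support $\supp(P)\subseteq\Sp(X)$. Since $\PERF(X)$ is rigid, \cite{Bal05} gives the following facts. The sets $\supp(P)$ are exactly the closed constructible subsets of the spectral space $\Sp(X)$. Their unions, the Thomason subsets, classify the thick $\otimes$-ideals. A morphism $f$ of stacks induces a map of spectra under which the preimage of $\supp(P)$ is $\supp(f^*P)$.

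\section{Extending perfect complexes}
In this section, $W$ is a well-nigh affine stack and $A=\Gamma(W,\Orb_W)$. The map $|W|\to\spec A$ is a homeomorphism, and every finite locally free affine covering of $W$ is integral over $A$ \cite[\S4.2]{Lau26}.

\begin{theorem}[{Lau \cite[Thm.~A \& Lem.~B]{Lau26}}]\label{T:lau}
Balmer's comparison map $\Sp(W)\to\spec^hH^*(W,\Orb)$ is a homeomorphism. For $w\in|W|$, the map $\Sp(\G_w)\to\Sp(W)$ is a homeomorphism onto the fibre over $w\in\spec A$.
\end{theorem}

The comparison map is natural in $W$. For homogeneous classes $\zeta_1,\dots,\zeta_n$, it identifies the support of $K(\zeta_1,\dots,\zeta_n)=\bigotimes_l\cone(\zeta_l)$ with $V(\zeta_1,\dots,\zeta_n)$.

\begin{lemma}\label{L:open}
If $V\subseteq W$ is a quasi-compact open, then $\Sp(V)\to\Sp(W)$ is a homeomorphism onto the preimage of $|V|\subseteq\spec A$.
\end{lemma}
\begin{proof}
Write $V=\bigcup_{l=1}^m W_{a_l}$ with $a_l\in A$. Theorem \ref{T:lau} identifies $\Sp(W_{a_l})$ with the open subset $D(a_l)\subseteq\Sp(W)$, compatibly with intersections. So the maps $\Sp(W_{a_l})\to\Sp(V)$ glue to a continuous map $\bigcup_lD(a_l)\to\Sp(V)$. It is surjective by Lemma \ref{L:mv}, and its composition with $\Sp(V)\to\Sp(W)$ is the inclusion.
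\end{proof}

\begin{definition}
A perfect complex $P$ on a stack $X$ is \emph{locally cellular} if every $i_x\colon\G_x\to X$ factors through an \'etale, finitely presented $f\colon X'\to X$ such that $f^*P\in\thick(\Orb_{X'})$.
\end{definition}

This property is stable under pullback. The next theorem is our substitute for Thomason's extension theorem.

\begin{theorem}[Extension with supports]\label{T:ext}
Let $j\colon V\subseteq W$ be a quasi-compact open and let $S\subseteq\Sp(W)$ be closed and constructible. Let $P\in\PERF(V)$ be locally cellular with $\supp(P)=S\cap\Sp(V)$. Then there is a $Q\in\thick(\Orb_W)$ with $\supp(Q)=S$ and $j^*Q\simeq P\oplus P[1]$.
\end{theorem}
\begin{proof}
Choose $K=K(\zeta_1,\dots,\zeta_n)$ with support $S$. Then $P\in\ideal{j^*\cone(\zeta_l)}$, so $\zeta_l$ acts nilpotently on $P$. Hence $P$ is, up to a shift, a summand of $P\otimes j^*\cone(\zeta_l^N)$ for large $N$, and so $P\in\thick(P\otimes j^*\cone(\zeta_l))$. Doing this for each $l$ and applying Lemma \ref{L:cellular} below, we get
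\[
P\in\thick(P\otimes j^*K)\subseteq\thick(j^*K).
\]

Write $V=\bigcup_lW_{a_l}$, and let $J_N$ be the dual of the fibre of $\Orb_W\to K(a_1^N,\dots,a_m^N)$. Then $J_N\in\thick(\Orb_W)$, $j^*J_N=\Orb_V$ and $\varinjlim J_N=j_*\Orb_V$. So for $Q_1,Q_2\in\thick(K)$, every morphism $j^*Q_1\to j^*Q_2$ is the restriction of a morphism $Q_1\to Q_2\otimes J_N$ in $\thick(K)$. It follows that the objects isomorphic to some $j^*Q_1$, with $Q_1\in\thick(K)$, form a full triangulated subcategory.

The complex $P$ is a summand of such an object, and the cone of the complementary projector is $P\oplus P[1]$. Thus $P\oplus P[1]\simeq j^*Q'$ for some $Q'\in\thick(K)$. Take $Q=Q'\oplus\bigl(K\otimes K(a_1,\dots,a_m)\bigr)$.
\end{proof}

\begin{lemma}\label{L:cellular}
If $V\subseteq W$ is a quasi-compact open and $P\in\PERF(V)$ is locally cellular, then $P\in\thick(\Orb_V)$.
\end{lemma}
\begin{proof}
Let $V_0\subseteq\spec A$ be the open subscheme corresponding to $V$. We first show that $P$ lies in $\thick(\Orb)$ \'etale-locally on $V_0$.

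Fix $w\in|V|$ and a factorization $\G_w\to X'\to V$ as in the definition. Let $A^h$ be the henselization of $A$ at $w$ and put $W^h=W\otimes_AA^h$. Let $Y_\bullet\to W^h$ be the base change of the \v Cech nerve of a finite locally free affine covering of $W$. Each $Y_n$ is integral over $A^h$ and has finitely many closed points. It is therefore a finite disjoint union of henselian local schemes. The scheme $Y_n\times_{W^h}\G_w$ is artinian, and it maps by a monomorphism onto the closed points of $Y_n$.

The sections of an \'etale stack over a henselian local scheme are the same as its sections over the closed point. So lifts to $X'$ of $Y_n\to V$ are equivalent to lifts of $Y_n\times_{W^h}\G_w\to V$. By descent, $\G_w\to X'$ extends to a $V$-morphism $W^h\to X'$. Since $X'\to V$ is finitely presented, this morphism is defined on $W\otimes_AA'$ for some \'etale neighbourhood $\spec A'\to V_0$ of $w$. This proves the local claim.

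Now let $\mathbf{R}=\RG(W,\Orb_W)$, an $E_\infty$-algebra over $A$. For $A'$ \'etale over $A$ we have $\RG(W\otimes_AA',\Orb)=\mathbf{R}\otimes_AA'$, and hence
\[
\thick(\Orb_{W\otimes_AA'})\simeq\PERF(\mathbf{R}\otimes_AA').
\]
The right side satisfies \'etale descent in $A'$. Consequently $P$ comes from a dualizable $\mathbf{R}$-module in $\DQ(V_0)$. As $V_0$ is quasi-affine, the unit $\mathbf{R}\otimes_A\Orb_{V_0}$ is a compact generator of this category of modules. Every dualizable module therefore lies in the thick subcategory generated by the unit.
\end{proof}

\section{The classification of thick $\otimes$-ideals}
\begin{proof}[Proof of Theorem \ref{T:main}]
Let $p\colon W\to X$ be a finitely presented Nisnevich covering with $W$ well-nigh affine. Choose $X_l$ and $W_l$ as in Theorem \ref{T:pres}. We prove the following by induction on $l$, the case $l=0$ being empty.
\begin{enumerate}
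\item[(a)] The map $\coprod_{x\in|X_l|}\Sp(\G_x)\to\Sp(X_l)$ is bijective, and it is an embedding on each $\Sp(\G_x)$.
\item[(b)] The map $\Sp(p^{-1}X_l)\to\Sp(X_l)$ is a quotient map.
\item[(c)] Every closed constructible subset of $\Sp(X_l)$ is the support of a locally cellular complex.
\end{enumerate}
Put $U=X_{l-1}$, $W'=W_l$ and $V=p^{-1}U\subseteq W'$. By Lemma \ref{L:open}, the spaces $\Sp(V)\subseteq\Sp(W')$ are quasi-compact opens of $\Sp(W)$. Let $g\colon\Sp(V)\to\Sp(U)$ be the induced map, and form the pushout of topological spaces
\[
T=\Sp(U)\amalg_{\Sp(V)}\Sp(W').
\]
It is the disjoint union of the open subspace $\Sp(U)$ and the closed subspace $\Sp(W')\setminus\Sp(V)$. In particular, it is a $T_0$-space. The natural continuous map $\kappa\colon T\to\Sp(X_l)$ is surjective by Lemma \ref{L:mv}. We will show that it is a homeomorphism.

An open subset of $T$ is a pair of opens $O_U\subseteq\Sp(U)$ and $O_{W'}\subseteq\Sp(W')$ with $O_{W'}\cap\Sp(V)=g^{-1}O_U$. Call it \emph{special} if both are quasi-compact.

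The special opens form a basis. Indeed, let $\xi$ be a point of $(O_U,O_{W'})$. If $\xi\in\Sp(U)$, choose a quasi-compact open $O$ with $\xi\in O\subseteq O_U$, and take $(O,g^{-1}O)$. Otherwise choose a quasi-compact open $N$ with $\xi\in N\subseteq O_{W'}$. The quasi-compact set $g(N\cap\Sp(V))$ lies in a quasi-compact open $O\subseteq O_U$, and we take $(O,N\cup g^{-1}O)$.

Let $(O_U,O_{W'})$ be special. By (c) for $U$, there is a locally cellular $P_U$ with support $\Sp(U)\setminus O_U$. Apply Theorem \ref{T:ext} to the pullback of $P_U$ to $V$ and to $S=\Sp(W)\setminus O_{W'}$. We obtain $Q\in\thick(\Orb_W)$ with support $S$ that agrees on $V$ with $P_U\oplus P_U[1]$. By Lemma \ref{L:mv}, the complexes $P_U\oplus P_U[1]$ and $Q|_{W'}$ glue to a perfect complex $P$ on $X_l$. It is locally cellular, because the residual gerbes outside $U$ lift to $W'$. By construction, $\kappa^{-1}\supp(P)$ is the complement of $(O_U,O_{W'})$.

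Thus every open subset of $T$ is the preimage of an open subset of $\Sp(X_l)$. Since $T$ is $T_0$ and $\kappa$ is surjective, $\kappa$ is a homeomorphism.

Every quasi-compact open of $\Sp(X_l)$ is special, so the construction of $P$ proves (c). Statement (a) follows from (a) for $U$ and Theorem \ref{T:lau}, because $W'\to X_l$ identifies the residual gerbes outside $V$ with those outside $U$. Finally, $g$ is a quotient map, so its pushout $\Sp(W')\to\Sp(X_l)$ is one too. This pushout factors through $\Sp(p^{-1}X_l)$, which gives (b). The induction is complete.

By (a), the map $\Pi(X)\to\Sp(X)$ is bijective. It is continuous by the definition of the topology on $\Pi(X)$, and it is open by (b).
\end{proof}

From now on we identify $\Pi(X)$ with $\Sp(X)$. The projection $\pi$ is continuous because it is so for well-nigh affine stacks. The section $\sigma$ is continuous because $\sigma^{-1}\supp(P)=\supph(P)$.

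\begin{lemma}\label{L:compact}
Let $X$ have finite stabilizers. A perfect complex $P$ on $X$ is compact in $\DQ(X)$ if and only if $\supp(P)\subseteq\sigma(|X|)$.
\end{lemma}
\begin{proof}
We begin with two observations about a well-nigh affine stack $W$, with finite locally free affine covering $v\colon Y\to W$.

First, the vector bundle $F=(v_*\Orb_Y)^\vee$ satisfies $\RHom(F,-)=\RG(Y,v^*(-))$. So $F$ is a compact generator of $\DQ(W)$ on which $H^{>0}(W,\Orb)$ acts as zero. Hence $\supp(F)=\sigma(|W|)$.

Second, for $Q\in\PERF(W)$ the set $D(Q)=\pi(\supp(Q)\setminus\supp(F))$ is closed in $|W|$. If $W$ is of finite type over $\Z$, then $H^*(W,\Orb)$ is finitely generated \cite[\S6]{Lau26}, and the claim follows from the properness of $\operatorname{Proj}$. In general, $(W,v,Q)$ is a cofiltered limit of triples $(W_\lambda,v_\lambda,Q_\lambda)$ of finite type, with affine transition maps \cite[\S\S4--5]{Lau26}. Then $\Sp(W)=\varprojlim\Sp(W_\lambda)$. By compactness of the constructible topology, $D(Q)$ is the intersection of the preimages of the closed sets $D(Q_\lambda)$.

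If $P$ is compact, then so is each $i_x^*P$, since $i_x$ is quasi-affine. The first observation, applied to $\G_x$, gives $\supp(P)\subseteq\sigma(|X|)$.

For the converse, use the induction and the notation of the preceding proof. We may assume that $X=X_l$ and that $P|_U$ is compact. Let $Q=P|_{W'}$. The second observation, applied locally on $W'$, shows that $D(Q)$ is closed in $|W'|$. It misses $W'\setminus V$. After replacing $W'$ by a quasi-compact open neighbourhood of $W'\setminus V$, we therefore have $Q\in\ideal{F|_{W'}}$, so $Q$ is compact.

Let $j\colon U\subseteq X$. For $M\in\DQ(X)$, let $\Gamma M$ be the fibre of $M\to j_*j^*M$. Lemma \ref{L:mv} gives a triangle
\[
\RHom_{W'}(Q,(\Gamma M)|_{W'})\to\RHom_X(P,M)\to\RHom_U(P|_U,M|_U).
\]
The outer terms commute with coproducts in $M$, so $P$ is compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:compact}]
Compact objects are perfect \cite{HR17a}. Since $P\otimes Q$ is a summand of $P\otimes(P^\vee\otimes P\otimes Q)$, a thick $\otimes$-ideal of $\DQ(X)^c$ is also an ideal of $\PERF(X)$. The first claim now follows from Theorem \ref{T:main} and Lemma \ref{L:compact}.

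If the diagonal is separated, then $\DQ(X)$ has a compact generator \cite[Thm.~A]{HR17a}. It vanishes at no point of $X$, so its support is $\sigma(|X|)$. Thus $\sigma$ embeds $|X|$ as a closed constructible subset, which gives the second claim.
\end{proof}

\begin{example}\label{E:nonsep}
Let $R$ be a discrete valuation ring of characteristic $p>0$. Let $N\subseteq(\Z/p)_R$ be the open subgroup obtained by deleting the non-zero points of the closed fibre, and put $X=B\bigl((\Z/p)_R/N\bigr)$. The generic point $\eta$ has trivial stabilizer and the closed point $s$ has stabilizer $\Z/p$. So $\Pi(X)$ consists of $\sigma(\eta)$, $\sigma(s)$ and one further point $\xi$ over $s$.

The continuous map $\spec^hR[t]=\Pi(B(\Z/p)_R)\to\Pi(X)$ shows that
\[
\sigma(\eta)\rightsquigarrow\xi\rightsquigarrow\sigma(s).
\]
Hence $\PERF(X)$ has four thick $\otimes$-ideals and $\DQ(X)^c$ has two, while $|X|$ has three Thomason subsets.
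\end{example}

\section{The classification of localizing $\otimes$-ideals}
A morphism of stacks $f$ induces a functor $f^*$ on ind-perfect complexes. Its right adjoint $f_\sharp$ preserves coproducts and satisfies the projection formula. Let
\[
y\colon\DQ(X)\to\IP(X),\qquad y(M)=\RHom(-,M)|_{\PERF(X)},
\]
be the restricted Yoneda functor. It is exact, it is the identity on $\PERF(X)$, and $y f_*=f_\sharp y$. It also commutes with filtered colimits of uniformly bounded below complexes.

The following d\'evissage is modelled on the one in \cite{Nee92}. It needs no hypothesis on the stabilizers.

\begin{lemma}\label{L:devissage}
Let $X$ be a noetherian algebraic stack.
\begin{enumerate}
\item If $M\in\DQ^b(X)$ is supported on a closed subset $Z$, then $y(M)$ lies in the localizing subcategory generated by the objects $i_{x\sharp}N$, where $x\in Z$ and $N\in\IP(\G_x)$.
\item Every $M\in\IP(X)$ lies in the localizing subcategory generated by the objects $i_{x\sharp}(i_x^*M\otimes N)$, where $x\in|X|$ and $N\in\IP(\G_x)$.
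\item The map \eqref{eq:fibres} is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use noetherian induction on $Z$. A quasi-coherent sheaf is the union of its coherent subsheaves, so we reduce to the case where $Z$ is integral and $M$ is a coherent sheaf on $Z$. Let $x$ be the generic point of $Z$. Then $i\colon\G_x\to Z$ is a flat quasi-affine monomorphism. So the cone of $M\to i_*i^*M$ is bounded, and its cohomology sheaves vanish at $x$. These sheaves are unions of coherent sheaves with smaller support, to which the inductive hypothesis applies.

For (2), apply (1) to $\Orb_X$ and tensor with $M$.

By (2), the functors $i_x^*$ are jointly conservative on $\IP(X)$. A jointly conservative family of coproduct-preserving $\otimes$-functors between rigidly-compactly generated categories is jointly surjective on Balmer spectra \cite{BCHS}. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:loc}]
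For $x\in|X|$, choose a finite normal extension $k$ of the residue field $\kappa(x)$ such that $\G_x\otimes k=BG$, with $G$ a finite group scheme. Let $b\colon BG\to\G_x$ be the projection and put $f=i_xb$. The algebra $H^*(G,k)=H^*(\G_x,\Orb)\otimes k$ is finitely generated \cite{FS97}, so the space $\Sp(\G_x)$ is noetherian.

Let $\xi\in\Sp(X)$ lie over $x$. The set $\pi^{-1}(\overline{\{x\}})$ is closed. It is constructible, since its complement is the image of the spectrum of an open substack. So it contains a closed constructible set $Y_1$ that meets the subspace $\Sp(\G_x)$ in the closure of $\xi$. The only generization of $\xi$ in $Y_1$ is $\xi$ itself. The points that are not generizations of $\xi$ form a Thomason subset $Y_2$, and $Y_1\setminus Y_2=\{\xi\}$.

We therefore have the Balmer--Favi idempotent $\Gamma_\xi=e(Y_1)\otimes f(Y_2)$ in $\IP(X)$, and the support $\Supp(M)=\{\xi:\Gamma_\xi\otimes M\neq0\}$; see \cite{BF11} and \cite[\S2]{BHS}. As $\Supp(\Gamma_\xi)=\{\xi\}$, every subset of $\Sp(X)$ is the support of a localizing $\otimes$-ideal.

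The idempotents $e(Y)$ and $f(Y)$ are compatible with pullback \cite{BF11}. In particular $i_{x'}^*\Gamma_\xi=0$ for $x'\neq x$. Also $b_\sharp b^*N\simeq N^{\oplus[k:\kappa(x)]}$. So by Lemma \ref{L:devissage}(2), we have $\xi\in\Supp(M)$ if and only if $f^*(\Gamma_\xi\otimes M)\ne0$.

By \cite{BIKP18}, in the form of \cite[Thm.~A]{BBIKP}, support gives a bijection between the localizing $\otimes$-ideals of $\IP(BG)$ and the subsets of $\Sp(BG)$. Hence $\xi\in\Supp(M)$ if and only if $\Supp(f^*M)$ meets the fibre of $\Sp(BG)\to\Sp(\G_x)$ over $\xi$. The group $\operatorname{Aut}(k/\kappa(x))$ acts transitively on this fibre and preserves $\Supp(f^*M)$. Thus $\Supp(f^*M)$ is the preimage of $\Supp(M)$.

Now let $\mathcal{L}$ be a localizing $\otimes$-ideal and suppose that $\Supp(M)\subseteq\Supp(\mathcal{L})$. For each $x$, the object $f^*M$ then lies in the localizing $\otimes$-ideal generated by $f^*\mathcal{L}$. By the projection formula, $f_\sharp(f^*M\otimes b^*N)\in\mathcal{L}$ for all $N\in\IP(\G_x)$. This object has $i_{x\sharp}(i_x^*M\otimes N)$ as a summand. So $M\in\mathcal{L}$ by Lemma \ref{L:devissage}(2).
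\end{proof}

\section{The Balmer spectrum of a stack with affine stabilizers}
In this section, $X$ is as in Theorem \ref{T:affine}. The essential point is the following.

\begin{theorem}[Realization of supports]\label{T:realize}
Let $x\in|X|$ and $P\in\PERF(\G_x)$. There is a $Q\in\PERF(X)$ with $\supph(Q)\subseteq\overline{\{x\}}$ and $\supp(i_x^*Q)=\supp(P)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:affine}]
The map \eqref{eq:fibres} is surjective by Lemma \ref{L:devissage}. By Theorem \ref{T:realize}, each $\Sp(\G_x)\to\Sp(X)$ is an embedding. Let $Q_x$ be a complex as in that theorem for $P=\Orb_{\G_x}$. If $x'\notin\overline{\{x\}}$, then $\supp(Q_x)$ contains $\Sp(\G_x)$ and misses $\Sp(\G_{x'})$. So \eqref{eq:fibres} is bijective, and it defines a map $\pi\colon\Sp(X)\to|X|$.

Let $Z\subseteq X$ be a closed substack. Then $\pi^{-1}|Z|=\bigcup_{x\in|Z|}\supp(Q_x)$. By Lemma \ref{L:devissage} for $Z$, this set is the image of $\Sp(Z)$, which is compact in the constructible topology. So finitely many of the $\supp(Q_x)$ cover it, and it is closed.
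\end{proof}

Suppose that $x$ has characteristic zero. Then $\Orb_{\G_x}$ is compact \cite[Thm.~C]{HR15}, and compact generators on $X$ restrict to compact generators on $\G_x$. So $\Sp(\G_x)$ is a point \cite[Thm.~C]{HR17b}, and Theorem \ref{T:realize} follows from the Thomason condition.

For points of positive characteristic we need some notation. Let $Z_1$ be the reduced closure of $x$, and let $h_n\colon Z_n\to X$ be the closed substack defined by the $n$th power of its ideal. A dense open of $Z_1$ is a gerbe over an affine scheme \cite[Thm.~B.2]{Ryd11}. So the non-empty opens of $Z_n$ have a cofinal system with affine transition maps. Its limit $\G_n$ is a nilpotent thickening of $\G_1=\G_x$. Let $g_n\colon\G_n\to X$ be the natural map.

\begin{lemma}\label{L:summand}
Let $x$ have positive characteristic and let $n\ge1$. There is a perfect complex $E$ on $X$, supported on $Z_1$, such that $g_n^*E$ has as a summand a vector bundle $C$ of rank $c\geq1$ whose frame bundle is an affine scheme.
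\end{lemma}
\begin{proof}
Since $\DQ(X)$ is compactly generated, the geometric stabilizer at $x$ does not contain $\mathbb{G}_a$ \cite[Thm.~1.1]{HNR19}. It is affine, so its reduced identity component is a torus. Hence there is a finite flat covering $v\colon BT\to\G_1$, where $T$ is a split torus over a finite extension of $\kappa(x)$.

Let $N$ be a faithful representation of $T$ containing the trivial one, and put $C_1=(v_*N)^\vee$. The stabilizer acts faithfully on $C_1$. Indeed, the kernel of its action on $v_*\Orb$ lies in $T$, and $v^*v_*N\to N$ is surjective. So the frame bundle of $C_1$ is an algebraic space. It has a finite flat covering by the affine scheme $\GL_c/T$, so it is affine.

We have $\RHom(C_1,-)=\RG(BT,N\otimes v^*(-))$, so $\Ext^{>0}(C_1,-)$ vanishes on quasi-coherent sheaves. Thus $C_1$ lifts without obstruction to a vector bundle $C$ on $\G_n$. Its frame bundle is again affine, and $\Ext^{>0}(C,-)$ again vanishes on quasi-coherent sheaves.

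Tensoring compact generators of $\DQ(X)$ with a perfect complex whose cohomological support is $|Z_1|$ gives compact generators for the complexes supported on $Z_1$. So $g_{n*}C$ is a filtered colimit of perfect complexes supported on $Z_1$. The counit $g_n^*g_{n*}C\to C$ is surjective on $\mathcal{H}^0$, because $g_n$ is a flat monomorphism followed by a closed immersion. Since $C$ is coherent, some term $E$ of the colimit gives a map $g_n^*E\to C$ that is surjective on $\mathcal{H}^0$. Finally, $\Hom(C,g_n^*E)=\Hom(C,\mathcal{H}^0(g_n^*E))$ surjects onto $\Hom(C,C)$, so this map has a section.
\end{proof}

The exterior power $\Lambda^m$ of finite projective modules extends uniquely to a polynomial functor of degree at most $m$ on perfect complexes \cite[Thm.~2.19]{BGMN}. By uniqueness, the extension is compatible with base change, so it is defined on every stack. It preserves retracts, and $\Lambda^m0=0$ for $m\geq1$. Hence, in Lemma \ref{L:summand},
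\begin{equation}\label{eq:wedge}
\supph(\Lambda^mE)\subseteq|Z_1|\quad\text{and}\quad\Lambda^mC\text{ is a summand of }g_n^*\Lambda^mE\qquad(m\geq1).
\end{equation}
In particular, $i_x^*\Lambda^cE$ has a line bundle as a summand. So for every point $x$, of any characteristic, there is a $K_x\in\PERF(X)$ supported on $\overline{\{x\}}$ with $\ideal{i_x^*K_x}=\PERF(\G_x)$.

\begin{lemma}\label{L:ext2}
Let $j\colon U\subseteq X$ be open. If $P\in\thick(j^*\PERF(X))$, then $P\oplus P[1]$ is the restriction of a perfect complex on $X$.
\end{lemma}
\begin{proof}
Let $\mathcal{S}\subseteq\PERF(X)$ be the ideal of complexes that vanish on $U$, and let $x\notin|U|$. The objects $i_x^*K_x\otimes N$ generate $\IP(\G_x)$, and $i_{x\sharp}(i_x^*K_x\otimes N)=K_x\otimes i_{x\sharp}N$. So $i_{x\sharp}$ takes values in $\operatorname{Ind}(\mathcal{S})$. By Lemma \ref{L:devissage}(1), we get $y(M)\in\operatorname{Ind}(\mathcal{S})$ for every $M\in\DQ^b(X)$ that vanishes on $U$.

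Let $P_1,P_2\in\PERF(X)$ and let $\phi\colon j^*P_1\to j^*P_2$ be a morphism. Take $M=\cone(P_2\to j_*j^*P_2)$. The composition $P_1\to j_*j^*P_2\to M$ factors through some $S\in\mathcal{S}$. So $\phi$ extends to a morphism from the fibre of $P_1\to S$ to $P_2$. Hence the restrictions of perfect complexes on $X$ form a full triangulated subcategory, and we conclude as in Theorem \ref{T:ext}.
\end{proof}

\begin{lemma}\label{L:push}
Let $h\colon Z\to Y$ be a closed immersion of noetherian stacks, and let $i\colon\G_x\to Z$ be a morphism. Let $N\in\DB(Z)$ be such that $h_*N$ is perfect. Suppose that some morphism $\Orb_Z\to N$ becomes a split monomorphism on $\G_x$. Then for $M\in\PERF(Z)$, the complex $Q=h_*(N\otimes M\otimes M^\vee)$ is perfect and $\supp(i^*h^*Q)=\supp(i^*M)$.
\end{lemma}
\begin{proof}
Locally on $Y$ we have $Q\in\thick(h_*N)$, so $Q$ is perfect.

The given morphism and the coevaluation of $M$ define a map $\Orb_Y\to Q$. Using the splitting, we can factor the coevaluation of $i^*M$ as
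\[
\Orb\to i^*h^*Q\to i^*N\otimes i^*(M\otimes M^\vee)\to i^*(M\otimes M^\vee).
\]
So $i^*M$ is a summand of $i^*h^*Q\otimes i^*M$, which gives $\supp(i^*M)\subseteq\supp(i^*h^*Q)$.

For the other inclusion, let $\G'$ be the derived fibre product $\G_x\times_YZ$, with projections $a$ and $b$. Its classical truncation is $\G_x$, on which $a$ is the identity and $b$ is $i$. By base change,
\[
i^*h^*Q=a_*\bigl(b^*N\otimes b^*(M\otimes M^\vee)\bigr).
\]
The complex $a_*b^*N=i^*h^*h_*N$ is perfect. So $b^*N$ has finitely many non-zero cohomology sheaves $\mathcal{H}^q$, and they are vector bundles on $\G_x$. By the projection formula, the Postnikov filtration of $b^*N$ induces a finite filtration of $i^*h^*Q$ with graded pieces $\mathcal{H}^q[-q]\otimes i^*(M\otimes M^\vee)$. Hence $i^*h^*Q\in\ideal{i^*M}$.
\end{proof}

\begin{lemma}\label{L:thickening}
Let $x$ have positive characteristic, let $n\geq1$ and let $P\in\PERF(\G_1)$. There is an $M\in\thick(g_n^*\PERF(X))$ with $\supp(M|_{\G_1})=\supp(P)$.
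\end{lemma}
\begin{proof}
The bundle $C$ of Lemma \ref{L:summand} gives presentations $\G_n=[\spec B/\GL_c]$ and $\G_1=[\spec B_1/\GL_c]$, where $B_1$ is a quotient of $B$. We regard $\GL_c$ as a group scheme over $\Z$.

Represent $P$ by a bounded complex of vector bundles. It is defined over a finitely generated $\GL_c$-stable subring of $B_1$. So we can choose a representation $V$, finite free over $\Z$, and an equivariant ring map $S=\operatorname{Sym}V\to B$ such that $P$ is defined over the image $S_0$ of $S$ in $B_1$. The stack $Y=[\spec S/\GL_c]$ is regular. Apply Lemma \ref{L:push} to $Z=[\spec S_0/\GL_c]$ and $N=\Orb_Z$. We get $Q\in\PERF(Y)$ with $\supp(Q|_{\G_1})=\supp(P)$. Put $M=Q|_{\G_n}$.

The category $\thick(g_n^*\PERF(X))$ is closed under tensor products and duals, and it contains each $\Lambda^mC$ by \eqref{eq:wedge}. For a dominant weight $\lambda$, put
\[
\Lambda^\lambda={\det}^{\lambda_c}\otimes\bigotimes_{m<c}(\Lambda^m\Z^c)^{\otimes(\lambda_m-\lambda_{m+1})}.
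\]
It now suffices to show that the $S\otimes\Lambda^\lambda$ generate $\PERF(Y)$ as a thick subcategory.

A coherent sheaf $F$ on $Y$ has a finite Koszul resolution with terms $S\otimes_\Z\Lambda^qV\otimes_\Z F$. Each term is a filtered colimit of sheaves $S\otimes V'$, where $V'$ is a finitely generated representation. So $F=y(F)$ lies in the localizing subcategory of $\IP(Y)$ generated by the $S\otimes V'$. Being compact there, it lies in the thick subcategory that they generate.

It remains to see that each $V'$ lies in the thick subcategory $\mathcal{T}$ generated by the $\Lambda^\lambda$. The representation $\Lambda^\lambda$ has highest weight $\lambda$, with multiplicity one. By induction on the dominance order, $\mathcal{T}$ contains every simple representation over $\mathbb{F}_\ell$, for every prime $\ell$. So it contains all finite torsion representations. Every irreducible representation over $\mathbb{Q}$ is a summand of some $\Lambda^\lambda\otimes\mathbb{Q}$. Up to isogeny, $V'$ is therefore a summand of a sum of the $\Lambda^\lambda$, and $V'\in\mathcal{T}$.
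\end{proof}

\begin{proof}[Proof of Theorem \ref{T:realize}]
We may assume that $x$ has positive characteristic. Take $E$ as in Lemma \ref{L:summand} for $n=1$, and put $K=\Lambda^cE\otimes(\Lambda^cE)^\vee$. Since $i_x^*\Lambda^cE$ has a line bundle as a summand, the unit $\Orb_X\to i_{x*}\Orb$ factors through the coevaluation $\Orb_X\to K$.

For $N\in\DB(Z_m)$ and $N'\in\DQ^b(Z_m)$ we have
\[
\Hom_X(N,N')=\varinjlim_{n\ge m}\Hom_{Z_n}(N,N').
\]
On affine schemes this follows from the Artin--Rees lemma. The general case follows by smooth descent, since the complexes of homomorphisms are uniformly bounded below. By induction on the number of cohomology sheaves of $K$, we can thus write $K=h_{n*}N$ with $N\in\DB(Z_n)$. After increasing $n$, the map $K\to i_{x*}\Orb$ also comes from $Z_n$. Then the morphism $\Orb_{Z_n}\to N$ adjoint to the coevaluation splits on $\G_x$.

For this $n$, choose $M$ as in Lemma \ref{L:thickening}. After replacing $M$ by $M\oplus M[1]$, it is built from objects of $g_n^*\PERF(X)$ by finitely many cones. These cones spread out from $\G_n$ to a non-empty open of $Z_n$. So there are a proper closed subset $Z'\subsetneq|Z_1|$, with open complement $j\colon U\subseteq X$, and a complex $M_U\in\thick(\PERF(X)|_{Z_n\cap U})$ that restricts to $M$.

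On $U$, put $Q_U=h_{n*}(N\otimes M_U\otimes M_U^\vee)$. By Lemma \ref{L:push}, we have $\supp(i_x^*Q_U)=\supp(P)$. The exact functor $h_{n*}(N\otimes-)$ sends the restriction of any $P'\in\PERF(X)$ to $j^*(K\otimes P')$. Hence $Q_U\in\thick(j^*\PERF(X))$. By Lemma \ref{L:ext2}, the complex $Q_U\oplus Q_U[1]$ extends to some $Q\in\PERF(X)$. This $Q$ is supported on $Z_1$ because $Z'\subseteq|Z_1|$.
\end{proof}

\appendix
\section{Nisnevich coverings}
An \'etale morphism $p\colon W\to X$, possibly non-representable, is a \emph{Nisnevich covering} if every $x\in|X|$ has a preimage $w$ such that $\G_w\to\G_x$ is an isomorphism.

\begin{theorem}[{Hall--Rydh \cite[Thm.~4.1 \& \S3]{HR18}}]\label{T:pres}
A stack $X$ with finite stabilizers has a finitely presented Nisnevich covering $p\colon W\to X$ with $W$ well-nigh affine. For any such $p$, there are quasi-compact opens
\[
\emptyset=X_0\subseteq\dots\subseteq X_r=X\qquad\text{and}\qquad p^{-1}X_{l-1}\subseteq W_l\subseteq p^{-1}X_l
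\]
such that $W_l\to X_l$ is an isomorphism over $(X_l\setminus X_{l-1})_{\mathrm{red}}$.
\end{theorem}

For representable morphisms, the nilpotence argument in the next lemma is the one in \cite[\S2]{Hal16}, which follows \cite{Tho97}.

\begin{lemma}\label{L:mv}
Let $U\subseteq X$ be a quasi-compact open. Let $f\colon X'\to X$ be \'etale, finitely presented and an isomorphism over $(X\setminus U)_{\mathrm{red}}$. Put $U'=f^{-1}U$. Then
\[
\DQ(X)\simeq\DQ(U)\times_{\DQ(U')}\DQ(X'),
\]
and likewise for $\PERF$. Moreover, $\Sp(U)\amalg\Sp(X')\to\Sp(X)$ is surjective.
\end{lemma}
\begin{proof}
We claim that $X$ is the pushout of $U\leftarrow U'\to X'$ in \'etale sheaves of spaces. As $U'\to X'$ is a monomorphism, the pushout of presheaves takes values in groupoids. So the claim can be checked on stalks.

Let $T\to X$ be a morphism from a strictly henselian local scheme. If the closed point maps into $U$, then $U_T=T$ and $U'_T=X'_T$. If it does not, then $U_T$ and $U'_T$ have no sections, and the groupoid of sections of $X'_T$ is contractible. In both cases the pushout of the groupoids of sections is contractible, which proves the claim. The equivalences follow by \'etale descent.

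Suppose that a morphism $\phi\colon P\to Q$ in $\PERF(X)$ vanishes on $U$ and on $X'$. By the Mayer--Vietoris sequence, $\phi=\partial t$ for some $t\colon P|_{U'}\to Q|_{U'}[-1]$. Then $\phi\otimes\phi=\partial(t\otimes\phi|_{U'})=0$. A $\otimes$-functor with rigid source that detects $\otimes$-nilpotence of morphisms is surjective on spectra \cite[Thm.~1.3]{Bal18}.
\end{proof}

\section{A stack with non-affine stabilizers}\label{A:elliptic}
\begin{theorem}
There is an algebraic stack $X$ of finite type over $\mathbb{C}$, with separated diagonal and satisfying the Thomason condition, for which \eqref{eq:fibres} is not injective.
\end{theorem}
\begin{proof}
Let $E$ be a complex elliptic curve and let $R=\mathbb{C}[\epsilon]/(\epsilon^2)$. By the Weil--Barsotti formula, the commutative extensions of $E_R$ by $\Gm$ that split modulo $\epsilon$ are classified by $H^1(E,\Orb)\cong\mathbb{C}$. Let $H$ be a non-trivial one. Put $H_0=H\otimes_R\mathbb{C}=\Gm\times E$, and let $\iota\colon BH_0\to BH$ be the inclusion.

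Let $L$ be the line bundle on $BH_0$ given by the projection to $\Gm$. For $n\neq0$, the bundle $L^n$ does not lift to $BH$. Indeed, a lift would split the pushout of $H$ along the $n$th power map of $\Gm$, but the class of $H$ is not torsion. Define
\[
X=\spec_{BH}\Bigl(\Orb\oplus\bigoplus_{n\geq1}\iota_*L^n\Bigr)=\bigl[\spec\bigl(R[t]/(\epsilon t)\bigr)/H\bigr].
\]
The locus $t=0$ is $BH$, and $X_{\mathrm{red}}=[\mathbb{A}^1/\Gm]\times BE$. So $X$ has an open point $u$, with $\G_u=BE$, and a closed point $z$, with $\G_z=BH_0$.

We first check the Thomason condition. Let $X'=[\spec(R[t]/(\epsilon t))/\Gm]$. The morphism $q\colon X'\to X$ is an $E$-torsor, so $q_*$ preserves perfect complexes. For $P\in\PERF(X')$, the projection formula gives
\[
\RHom((q_*P)^\vee,-)=\RG(X',P\otimes q^*(-)).
\]
So the complexes $(q_*P)^\vee$ are compact generators. Also, $q_*\cone(t)$ has cohomological support $\{z\}$.

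We have $H^*(BE,\Orb)=\mathbb{C}[\zeta]$ with $\zeta$ of degree $2$. Pull $\zeta$ back along $BH\to BE$. The obstruction to lifting $L^n$ is the image of the identity in the exact sequence
\[
\Hom_{BH_0}(L^n,L^n)\to\Ext^2_{BH_0}(L^n,L^n)\to\Ext^2_{BH}(\iota_*L^n,\iota_*L^n).
\]
The middle term is $\mathbb{C}\zeta$. For $n\neq0$ the obstruction is non-zero, so $\zeta$ acts as zero on $\iota_*L^n$. For every $P\in\PERF(X)$ and $n\neq 0$ we deduce that
\begin{equation}\label{eq:weights}
H^*(BH_0,P\otimes L^n)[\zeta^{-1}]=H^*(BH,P\otimes\iota_*L^n)[\zeta^{-1}]=0.
\end{equation}

Put $M_n=H^*(X_{\mathrm{red}},P\otimes L^n)[\zeta^{-1}]$. By \eqref{eq:weights}, the map $t\colon M_{n+1}\to M_n$ is bijective for $n\neq0$. The $\Gm$-weights of $P|_{X_{\mathrm{red}}}$ are bounded below, so $M_n=0$ for $n\gg0$, and hence for all $n\geq1$. Therefore
\begin{equation}\label{eq:same}
H^*(BH_0,P)[\zeta^{-1}]\cong M_0\cong\varinjlim_{n\to-\infty}M_n=H^*(\G_u,P)[\zeta^{-1}].
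\end{equation}

Every coherent sheaf on $BE$ is trivial, so $\PERF(BE)=\thick(\Orb)$. It follows that $H^*(BE,-)[\zeta^{-1}]$ satisfies a K\"unneth formula over the graded field $\mathbb{C}[\zeta^{\pm1}]$. Its kernel is thus a prime $\mathfrak{p}\in\Sp(BE)$.

Consider $i_u\colon BE\to X$ and the composition $f\colon BE\to BH_0=\G_z\to X$. We have $H^*(BE,f^*P)=\bigoplus_nH^*(BH_0,P\otimes L^n)$. By \eqref{eq:weights} and \eqref{eq:same}, we get $f^*P\in\mathfrak{p}$ if and only if $i_u^*P\in\mathfrak{p}$. So a point of $\Sp(\G_u)$ and a point of $\Sp(\G_z)$ have the same image in $\Sp(X)$.
\end{proof}

\end{document}
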